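\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clai}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\mathrm{Lip}}

\title{Thin annuli for invariant measures of positive entropy
and the Poisson law for visits to balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a $C^{2+\alpha}$ diffeomorphism of a compact Riemannian
manifold and let $\mu$ be an ergodic measure of positive entropy. We
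show that for almost every $x$ and every $\kappa>1$,
$$\lim_{r\to 0}\frac{\mu\big(B(x,r+r^\kappa)\smallsetminus
B(x,r-r^\kappa)\big)}{\mu(B(x,r))}=0.$$
The same is true for non-invertible maps if $\log|\det Df|$ is
integrable. No radius is excluded, and nothing is assumed about
conformality, absolute continuity or the dimension of $\mu$. For these
systems, this solves the thin annuli problem from the theory of return
times. We deduce that if $\mu$ is also exponentially mixing of all
orders, then the visits to a small ball around a typical point follow
a Poisson law. This covers all equilibrium states of H\"older
potentials on mixing basic sets, in any dimension.
\end{abstract}

\section{Introduction}

Let $f$ be a smooth map of a compact Riemannian manifold $M$, and let
$\mu$ be an ergodic invariant probability measure. A typical orbit
enters the ball $B(x,r)$ with frequency $\mu(B(x,r))$. When $f$ mixes
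fast enough, the times of these visits, suitably rescaled, are
expected to converge to a Poisson process as $r\to0$. For targets
defined by a symbolic coding, such results go back to Pitskel
\cite{Pi} and Hirata \cite{Hi}. For metric balls there is an
additional difficulty. Mixing estimates apply to Lipschitz functions,
or to unions of cylinders, so the ball has to be approximated. The
error is the measure of an annulus
$$S_\kappa(x,r)=B(x,r+r^\kappa)\smallsetminus B(x,r-r^\kappa),
\qquad \kappa>1,$$
and one needs to know that
\begin{equation}\label{TA}
\mu(S_\kappa(x,r))=o\big(\mu(B(x,r))\big)\qquad\text{as } r\to0.
\end{equation}
Deciding whether this holds at almost every point is known as the
\emph{thin annuli problem}. Invariant measures are usually singular
and not doubling, and (\ref{TA}), or a variant of it, appears as a
hypothesis in many limit theorems; see for instance
\cite{Sa2,PS,HW}.

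Several cases are understood. A covering argument is enough when the
dimension of $\mu$ exceeds $\dim M-1$; Buczolich and Seuret \cite{BuS}
examine what can and cannot be deduced from dimensions alone. For
smooth measures and SRB measures, one can rely on the Lebesgue measure
of $M$ or of the unstable leaves \cite{Do,CC,SB}. For an arbitrary
measure on $\R^d$, Hochman \cite{Ho} proved that the sphere itself is
negligible compared with the ball, but his theorem gives no control on
annuli of polynomial width. The work closest to ours is that of
Pawelec, Urba\'nski and Zdunik \cite{PUZ}. They solved the problem for
a large class of \emph{conformal} systems. For non-conformal ones,
such as expanding repellers and endomorphisms of projective spaces,
they obtained the annulus estimate and the exponential law for return
times after removing a small set of radii. To our knowledge, the
question for all radii has remained open, even for Gibbs measures of
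Anosov diffeomorphisms of arbitrary dimension.

In this article, we prove (\ref{TA}) for every $\kappa>1$ and for
\emph{every} ergodic measure of positive entropy of a $C^{2+\alpha}$
diffeomorphism. Non-invertible maps are allowed as well, under the
usual integrability condition (Theorem~\ref{main}). The statement is
false in zero entropy, and it is false for cubes in place of
Riemannian balls (see \S\ref{sharp}).

Our method comes from the geometry of doubling spaces. Tessera
\cite{T} (see also Colding and Minicozzi \cite[Lemma~3.3]{CM}) showed
that in a doubling geodesic space, spheres are polynomially small
compared with balls, at every radius. The idea is that each small
piece of a thin shell has nearby a set of comparable mass which lies
in a thicker shell but not in the thin one. The mass is therefore
multiplied by a definite factor whenever the shell is thickened, and
logarithmically many steps give a power. In \cite{T} the nearby set is
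reached along a geodesic, and its mass is controlled by the doubling
property. We keep this scheme, but both ingredients have to be
replaced, since our measure may have no mass in the radial direction.
The small pieces will be pieces of unstable manifolds. Recurrence will
take the place of doubling, and the strict convexity of the squared
distance will take the place of geodesics.

As an application, we obtain the Poisson law along all radii for the
systems above that are exponentially mixing of all orders
(Theorem~\ref{poisson}).

\section{Main results}

\subsection{Measures with thin annuli}

Throughout, $M$ is a compact $C^\infty$ Riemannian manifold without
boundary, $d$ is its distance, and balls are closed.

\begin{defn}
A Borel probability measure $\mu$ on $M$ \emph{has thin annuli} if for
$\mu$-almost every $x$, (\ref{TA}) holds for every $\kappa>1$.
\end{defn}

We will use two general facts about a probability measure $\mu$ on
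$M$. One is the Lebesgue--Besicovitch differentiation theorem. The
other is that for almost every $x$, every $\eta>0$ and all small
enough $r$,
\begin{equation}\label{general}
\mu(B(x,3r))\leq r^{-\eta}\mu(B(x,r)),\qquad
\mu(B(x,r))\geq r^{\dim M+1}
\end{equation}
(compare \cite{BS}). Indeed, covering $M$ by balls of radius $\rho/2$
gives
$$\int\frac{\mu(B(x,6\rho))}{\mu(B(x,\rho))}\,d\mu(x)\leq C,\qquad
\int\frac{d\mu(x)}{\mu(B(x,\rho))}\leq C\rho^{-\dim M},$$
and (\ref{general}) follows from Markov's inequality and the
Borel--Cantelli lemma along $\rho=2^{-j}$.

\subsection{The main theorem}

\begin{thm}\label{main}
Let $f:M\to M$ be a map of class $C^{2+\alpha}$, with $0<\alpha\leq1$.
Let $\mu$ be an ergodic invariant probability measure of positive
entropy such that $\log|\det Df|\in L^1(\mu)$. Then $\mu$ has thin
annuli.
\end{thm}

The integrability condition is automatic for diffeomorphisms and local
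diffeomorphisms. Zero Lyapunov exponents are permitted. We will derive
Theorem~\ref{main} from a polynomial estimate which is uniform in the
center.

\begin{thm}\label{quant}
Let $f$ and $\mu$ be as in Theorem~\ref{main}, and let $\kappa>1$ and
$0<\theta<1$. There exist $\delta,r_0>0$ and a measure
$\mu'\leq\mu$ of total mass at least $1-\theta$ such that
$$\mu'(S_\kappa(x,r))\leq r^\delta\mu(B(x,3r))
\qquad\forall x\in M,\ \forall r<r_0.$$
\end{thm}

\begin{rem}\label{local}
These theorems also apply to a map $f:\Omega\to\R^d$ defined on an
open subset of $\R^d$, if $\mu$ has compact support in $\Omega$. It
suffices to multiply $f$ by a cutoff function equal to $1$ near the
support, and to view the result as a self-map of a large flat torus.
\end{rem}

\subsection{Sharpness of the hypotheses}\label{sharp}

The Lebesgue measure shows that one cannot take $\kappa=1$.

\medskip\noindent{\bf Positive entropy.} Let $f(x)=2x$ on $\R/\Z$.
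Choose an irrational $\omega$ such that $|\omega-p/q|\leq 1/(10q^3)$
for infinitely many reduced fractions $p/q$, and put
$$h(t)=\sum_{n\geq1}2^{-n}\lfloor t+n\omega\rfloor.$$
This is a strictly increasing pure jump function, with a jump $2^{-n}$
at each point of $-n\omega+\Z$. We have $h(t+1)=h(t)+1$, and
$h(t+\omega)=2h(t)$ modulo $1$. The image $\nu$ of the Lebesgue
measure under $h$ is a Sturmian measure: it is $f$-invariant, ergodic,
non-atomic and of zero entropy.

Let $q$ be one of the above denominators, and let
$I_j=[(j+0.2)/q,(j+0.8)/q]$ for $0\leq j<q$. These intervals contain
no jump of index $n\leq q^2$, and consecutive ones are separated by a
jump of index $n\leq q$. So the sets $h(I_j)$ have diameter at most
$2^{-q^2}$ and lie at mutual distance at least $2^{-q}$. Given
$x\in h(I_j)$, define $r$ so that $r+2^{-q^2}$ is the distance from
$x$ to the nearest other set $h(I_i)$. Then $\nu(B(x,r))\leq1.4/q$,
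while $h(I_i)\subset S_\kappa(x,r)$ as soon as $q$ is large in terms
of $\kappa$. Letting $q\to\infty$, we find a set of measure at least
$0.6$ on which
$$\limsup_{r\to0}\frac{\nu(S_\kappa(x,r))}{\nu(B(x,r))}\geq\frac37
\qquad\forall\kappa>1.$$

\noindent{\bf Round balls.} The product of $\nu$ with the Lebesgue
measure is ergodic and has positive entropy for $f\times f$. The same
lower bound holds for this product if balls are defined by the
supremum norm. Thus the curvature of spheres has to enter the proof of
Theorem~\ref{main}.

\section{Consequences for return times}

Write $\|g\|_{\Lip}$ for the sum of $\sup|g|$ and the Lipschitz
constant of $g$.

\begin{defn}
The system $(f,\mu)$ is \emph{exponentially mixing of all orders} if
for every $k\geq2$ there are $C_k,c_k>0$ such that
$$\Big|\int\prod_{i=1}^k g_i\circ f^{n_i}\,d\mu
-\prod_{i=1}^k\int g_i\,d\mu\Big|
\leq C_k\,e^{-c_k\min_i(n_{i+1}-n_i)}\prod_{i=1}^k\|g_i\|_{\Lip}$$
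for all Lipschitz functions $g_1,\dots,g_k$ and all integers
$0\leq n_1\leq\dots\leq n_k$.
\end{defn}

\begin{thm}\label{poisson}
Let $f$ and $\mu$ be as in Theorem~\ref{main}, and assume that
$(f,\mu)$ is exponentially mixing of all orders. Then for almost every
$x$, the following holds as $r\to0$, with $B=B(x,r)$.
\begin{enumerate}
\item Let $I\subset(0,\infty)$ be a finite union of bounded intervals.
If $y$ has law $\mu$, then
$$\#\{n\geq1:\ n\mu(B)\in I,\ f^n(y)\in B\}$$
converges in law to a Poisson variable whose mean is the length $|I|$.
\item Let $\tau_B(y)=\inf\{n\geq1:f^n(y)\in B\}$. Then $\mu(B)\tau_B$
converges in law to an exponential variable of mean $1$, both under
$\mu$ and under $\mu(\,\cdot\,|B)$.
\end{enumerate}
\end{thm}

\begin{cor}
The conclusions of Theorems~\ref{main} and~\ref{poisson} hold for:
\begin{enumerate}
\item the equilibrium state of any H\"older potential on an infinite,
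topologically mixing basic set of a $C^{2+\alpha}$ diffeomorphism, or
on an infinite, topologically mixing repeller of a $C^{2+\alpha}$ map;
\item the measure of maximal entropy of any holomorphic endomorphism
of $\mathbf{P}^k(\mathbf{C})$ of degree at least $2$;
\item the measure of maximal entropy of any complex H\'enon map.
\end{enumerate}
\end{cor}

All these measures have positive entropy. In the first case, mixing of
all orders follows from the exponential $\psi$-mixing of Gibbs
measures \cite{Bo}. In the second case it is proved in \cite{DNS}, and
$\log|\det Df|$ is integrable because the Lyapunov exponents are
positive \cite{BrD}. In the third case we use \cite{BD} and
Remark~\ref{local}.

\section{Remarks and questions}

Our results leave the following points open.

\begin{que}
Is Theorem~\ref{main} true for $C^{1+\alpha}$ maps?
\end{que}

The proof detects the curvature of a sphere through a Taylor expansion
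of order two. It says nothing about maps of lower regularity, nor
about maps with discontinuities, such as billiards.

\begin{que}
For Gibbs measures of Anosov diffeomorphisms, is the ratio in
(\ref{TA}) bounded by a positive power of $r$ at almost every point?
\end{que}

Theorem~\ref{quant} gives such a bound only after a set of small
measure has been discarded. Accordingly, we obtain no rate of
convergence in Theorems~\ref{main} and~\ref{poisson}.

\section{Proofs}

We first put the iteration on shells in a form suited to dynamics. In
\S\ref{pieces} and \S\ref{lin} we describe the pieces to which it will
be applied. Theorems~\ref{quant} and~\ref{main} are proved in
\S\ref{mainproof}, and Theorem~\ref{poisson} in \S\ref{poissonproof}.

\subsection{A preliminary lemma on shells}

The next lemma is a conditional version of the iteration in
\cite[\S5.1]{T}. The comparison between consecutive shells is only
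required at certain scales, which may depend on the point, as in the
theory of mean porous sets \cite{KR}.

\begin{lem}\label{shell}
Let $(X,m)$ be a probability space with an increasing sequence of
$\sigma$-algebras $\mathcal F_n$, and let $A_n\in\mathcal F_n$ be a
decreasing sequence of sets. Fix integers $K\geq2$ and $n_0<n_1$. Say
that $n\in[n_0,n_1)$ is a \emph{shell time} for $y$ if
\begin{equation}\label{shelltime}
m(A_n\smallsetminus A_{n+K}\,|\,\mathcal F_n)(y)\geq 1/K.
\end{equation}
Then the set of points of $\bigcap_nA_n$ which have at least $N$ shell
times has measure at most $K(1-1/K)^{N/K}m(A_{n_0})$.
\end{lem}

\begin{proof}
Let $t_0<\dots<t_{l-1}$ be the elements of $[n_0,n_1)$ in a given
class modulo $K$, and let $t_l=t_{l-1}+K$. Denote by $N_j(y)$ the
number of shell times for $y$ among $t_0,\dots,t_{j-1}$, and put
$$Z_j=(1-1/K)^{-N_j}\one_{A_{t_j}}.$$
The function $N_{j+1}$ is $\mathcal F_{t_j}$-measurable. The
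conditional probability of $A_{t_{j+1}}$ given $\mathcal F_{t_j}$
vanishes outside $A_{t_j}$, and it is at most $1-1/K$ where $t_j$ is a
shell time. Hence $\int Z_{j+1}\,dm\leq\int Z_j\,dm$, and so
$\int Z_l\,dm\leq m(A_{n_0})$. A point with $N$ shell times has at
least $N/K$ of them in one of the $K$ classes. Markov's inequality
finishes the proof.
\end{proof}

\subsection{Unstable pieces}\label{pieces}

From now on, $f$ and $\mu$ are as in Theorem~\ref{main}. Let $(X,F,m)$
be the natural extension of $(M,f,\mu)$. Thus $X$ is the compact
metrizable space of sequences $y=(y_0,y_{-1},\dots)$ with
$f(y_{-n-1})=y_{-n}$, the homeomorphism $F$ applies $f$ to each
coordinate, and $m$ is the ergodic invariant measure which projects to
$\mu$ under $\pi(y)=y_0$. For a diffeomorphism, $X$ is just $M$.

We need one result from smooth ergodic theory. It is due to Ledrappier
and Strelcyn \cite{LS} and Ledrappier and Young \cite[\S3.1 and
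Corollary~5.3]{LY} for $C^2$ diffeomorphisms. For $C^2$ maps with
$\log|\det Df|$ integrable, it is due to Qian and Zhu \cite{QZ} (see
also \cite[Chapter~VII]{QXZ}).

\begin{thm}\label{partition}
There is a measurable partition $\xi$ of $X$ such that
\begin{enumerate}
\item[(a)] $F^{-1}\xi$ refines $\xi$;
\item[(b)] $H_m(F^{-1}\xi\,|\,\xi)=h_\mu(f)$;
\item[(c)] for almost every $y$, the quantity
$\sup_{z\in\xi(y)}d(y_{-n},z_{-n})$ tends to $0$ exponentially fast.
\end{enumerate}
\end{thm}

This is the usual increasing partition subordinate to the unstable
manifolds. Property (c) holds because, by construction, a backward
iterate of $\xi(y)$ is contained in a local unstable manifold.

Let $\mathcal F_n$ be the $\sigma$-algebra associated with
$F^{-n}\xi$. Let $m_y^n$ be the corresponding conditional measures,
and let $\Sigma^n_y\subset X$ be the support of $m^n_y$. We drop the
index $n$ when it is $0$. By invariance of $m$,
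$$m^n_y=F^{-n}_*m_{F^ny},\qquad \Sigma^n_y=F^{-n}\Sigma_{F^ny}.$$
As the entropy in (b) is finite, $m^1_y$ is the normalized restriction
of $m_y$ to a set of positive measure. Consequently
\begin{equation}\label{nested}
F^{-1}\Sigma_{y}\subset\Sigma_{F^{-1}y},\qquad
y\in\Sigma^{n+1}_y\subset\Sigma^n_y.
\end{equation}
Here and below, we remove an invariant null set, so that statements
which are true almost everywhere hold along entire orbits.

The size of the pieces is measured by
$$D_n(y)=\max_{z\in\Sigma_y}d(y_{-n},z_{-n}).$$

\begin{lem}\label{rate}
There is a constant $0<\chi<\infty$ such that for almost every $y$,
$$\limsup_{n\to\infty}\frac1n\log D_n(y)=-\chi.$$
Moreover, the diameter of $\Sigma^n_y$ in $X$ tends to $0$ almost
everywhere.
\end{lem}

\begin{proof}
By (\ref{nested}), $D_{n+1}(y)\leq D_n(F^{-1}y)$. The upper limit is
therefore monotone along orbits, hence almost everywhere equal to a
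constant $-\chi$. By (c), $\chi>0$. If $D_0$ vanished almost
everywhere, then so would all the $D_n$. The measures $m_y$ would be
Dirac masses, and (b) would give $h_\mu(f)=0$. So $D_0>0$ on a set of
positive measure. Since $D_0\leq\Lip(f)^nD_n$, we get $\chi<\infty$.

The coordinate of index $-j$ of a point of $\Sigma^n_y$ is within
$D_{n+j}(F^ny)$ of $y_{-j}$. Almost every orbit returns infinitely
often to a set on which $D_i\leq Ce^{-\chi i/2}$ for all $i$. The
diameter of $\Sigma_y^n$ tends to $0$ along these returns, and it is
non-increasing.
\end{proof}

\subsection{Linearization up to order two}\label{lin}

The piece $\Sigma^n_y$ is an extremely distorted copy of
$\Sigma_{F^ny}$. We will show that a smooth function on it is
nevertheless described, up to an error much smaller than
$e^{-2\chi n}$, by an element of a finite-dimensional space which
depends only on $F^ny$. This is an elementary variant of the theory of
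non-stationary normal forms \cite{GK,KS,Me}, and we prove what we need
directly.

If $J$ is an invertible linear cocycle over $F$ and $v$ is a vector in
some fiber, we write $J^nv$ for its $n$-th iterate, $n\in\Z$.

\begin{lem}\label{shadow}
Let $J$ be an invertible measurable linear cocycle over $(X,F,m)$ such
that $\log^+\|J^{\pm1}\|$ are integrable. Let $0<b<b'$, and assume
that $[b,b']$ contains no Lyapunov exponent. Let $\Pi$ be the
Oseledets projection onto the sum of the spaces with exponent less
than $b$. For almost every $y$ there is $C(y)<\infty$ with the
following property. Suppose that vectors $v_n$ in the fibers over
$F^{-n}y$ satisfy
$$|v_0|\leq R,\qquad |Jv_{n+1}-v_n|\leq Re^{-b'n}\quad\forall n\geq0.$$
Then $J^n\Pi v_n$ converges to a vector $v$, at a rate depending only
on $y$ and $R$, and
$$|v_n-J^{-n}v|\leq C(y)Re^{-bn}\quad\forall n\geq0.$$
\end{lem}

\begin{proof}
Put $\Pi'=1-\Pi$ and $\eta=(b'-b)/2$. By the theorem of Oseledets, in
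its usual form with tempered constants, there is $C'(y)$ such that on
the fiber over $F^{-j}y$,
$$\|J^i\Pi\|\leq C'(y)e^{\eta j+bi},\qquad
\|J^{-i}\Pi'\|\leq C'(y)e^{\eta j-b'i}\qquad\forall i,j\geq0.$$
Let $\rho_j=Jv_{j+1}-v_j$. Then
$J^{j+1}\Pi v_{j+1}-J^j\Pi v_j=J^j\Pi\rho_j$ has norm at most
$C'(y)Re^{-\eta j}$, which proves the convergence. Furthermore,
$$\Pi v_n-J^{-n}v=-\sum_{j\geq n}J^{j-n}\Pi\rho_j,\qquad
\Pi'v_n=J^{-n}\Pi'v_0+\sum_{j<n}J^{-(n-j)}\Pi'\rho_j.$$
Both expressions have norm at most a constant times
$C'(y)Re^{-(b'-\eta)n}$.
\end{proof}

For $p\in M$, let $E_p=T_pM\oplus\mathrm{Sym}^2T_pM$. Let
$u(p,q)\in T_pM$ be a continuous function of $(p,q)\in M\times M$
which equals $\exp_p^{-1}(q)$ near the diagonal, and put
$$U(p,q)=\big(u(p,q),\,u(p,q)\otimes u(p,q)\big)\in E_p.$$
The terms of degree one and two in the Taylor expansion of a function
$\varphi$ in exponential coordinates define a linear form
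$P_p\varphi$ on $E_p$. For all $p,q\in M$,
\begin{equation}\label{taylor}
\big|\varphi(q)-\varphi(p)-P_p\varphi(U(p,q))\big|
\leq C\|\varphi\|_{C^3}\,d(p,q)^{2+\alpha}.
\end{equation}
In the same way, write
$$\exp_{f(p)}^{-1}f(\exp_pu)=D_pf(u)+H_p(u\otimes u)+O(|u|^{2+\alpha}),$$
and define a linear map $J_p:E_p\to E_{f(p)}$ by
$$J_p(u,Q)=\big(D_pf(u)+H_p(Q),\ (D_pf\otimes D_pf)(Q)\big).$$
Then, for all $p,q\in M$,
\begin{equation}\label{pseudo}
\begin{aligned}
|D_pf(u(p,q))-u(f(p),f(q))|&\leq Cd(p,q)^2,\\
|J_p(U(p,q))-U(f(p),f(q))|&\leq Cd(p,q)^{2+\alpha}.
\end{aligned}
\end{equation}
We regard $Df$, $Df\otimes Df$ and $J$ as cocycles over $F$. They are
bounded, and the norms of their inverses are bounded by a constant
times a negative power of $|\det Df|$. So they satisfy the
integrability hypothesis of Lemma~\ref{shadow}.

Fix $0<\gamma<\alpha\chi/2$ so small that $Df$ has no exponent in
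$(\chi,\chi+2\gamma]$ and $J$ has no exponent in
$(2\chi,2\chi+2\gamma]$.

\begin{prop}\label{linear}
For almost every $y$ there is a continuous map
$v_y:\Sigma_y\to E_{y_0}$, depending measurably on $y$, with the
following properties. Here $L_y$ denotes the linear span of
$v_y(\Sigma_y)$.
\begin{enumerate}
\item There is $C(y)<\infty$ such that for all $z\in\Sigma_y$ and
$n\geq0$,
$$|U(y_{-n},z_{-n})-J^{-n}v_y(z)|\leq C(y)e^{-(2\chi+\gamma)n}.$$
\item $J(L_y)=L_{Fy}$.
\item $L_y$ contains a vector $w=(w',Q)$ with $\tr Q=1$ and
$\limsup_{n\to+\infty}\frac1n\log|J^nw|\leq2\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{pseudo}), Lemma~\ref{rate} and the inequality
$(2+\alpha)\chi>2\chi+2\gamma$, Lemma~\ref{shadow} applies to the
vectors $U(y_{-n},z_{-n})$ with $b=2\chi+\gamma$ and
$b'=2\chi+2\gamma$. The constant $R$ does not depend on
$z\in\Sigma_y$. So
$$v_y(z)=\lim_{n\to\infty}J^n\Pi\,U(y_{-n},z_{-n})$$
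is a uniform limit of continuous functions of $z$, and the first
property holds.

The formula shows that $v_{F^{-1}y}(F^{-1}z)=J^{-1}v_y(z)$. By
(\ref{nested}), it follows that $J^{-1}(L_y)\subset L_{F^{-1}y}$.
Hence $\dim L_y$ is monotone along orbits, and so it is almost
everywhere constant. This gives the second property.

For the third one, we apply Lemma~\ref{shadow} to the cocycle $Df$ and
the vectors $u_n=u(y_{-n},z_{-n})$, with $b=\chi+\gamma$ and
$b'=\chi+2\gamma<2\chi$. We obtain a vector $t(z)\in T_{y_0}M$, whose
forward iterates grow at exponential rate at most $\chi$, such that
\begin{equation}\label{first}
|u_n-Df^{-n}t(z)|\leq C(y)e^{-(\chi+\gamma)n}
\qquad\forall z\in\Sigma_y,\ \forall n\geq0.
\end{equation}
For large $n$ we have $|u_n|=d(y_{-n},z_{-n})$ for all
$z\in\Sigma_y$. If $t$ vanished identically, we would get
$D_n(y)=O(e^{-(\chi+\gamma)n})$, which contradicts Lemma~\ref{rate}.
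So we can choose $z$ with $t=t(z)\neq0$.

Let $Q_0$ be the second component of $v_y(z)$. We claim that
$Q_0=t\otimes t$. Consider the iterates of $Q_0-t\otimes t$ under
$Df\otimes Df$. In positive time they grow at rate at most $2\chi$,
because $v_y(z)$ is in the range of $\Pi$. In negative time, the
first property, (\ref{first}) and Lemma~\ref{rate} show that the
iterates of order $-n$ of $Q_0$ and of $t\otimes t$ are both within
$e^{-(2\chi+\gamma)n+o(n)}$ of $u_n\otimes u_n$. So a nonzero
Oseledets component of $Q_0-t\otimes t$ would have an exponent at most
$2\chi$ and at least $2\chi+\gamma$. This proves the claim, and we
take $w=v_y(z)/|t|^2$.
\end{proof}

The next lemma will replace the doubling property.

\begin{lem}\label{hole}
For almost every $y$, the following holds for all large enough
integers $K$. For every linear form $\ell$ on $L_y$,
\begin{equation}\label{holeeq}
m_y\big\{z:\ \Sigma^K_z\subset\Sigma_y\ \text{ and }\
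|\ell\circ v_y|\geq\|\ell\|/K\text{ on }\Sigma^K_z\big\}\geq1/K.
\end{equation}
\end{lem}

\begin{proof}
Choose points $z^i\in\Sigma_y$ whose images under $v_y$ form a basis
of $L_y$. There is $c>0$ such that
$\max_i|\ell(v_y(z^i))|\geq2c\|\ell\|$ for every $\ell$. The set
$$O_i=\{z\in\Sigma_y:\ |v_y(z)-v_y(z^i)|<c\}$$
is nonempty and open in $\Sigma_y$, so $m_y(O_i)>0$. For $m_y$-almost
every $z\in O_i$, the sets $\Sigma^K_z$ contain $z$, lie in
$\Sigma_z=\Sigma_y$, and have diameter tending to $0$. Hence, for
large $K$, we have $m_y\{z:\Sigma^K_z\subset O_i\}\geq1/K$ for every
$i$. Finally, for each $\ell$ we have $|\ell\circ v_y|\geq c\|\ell\|$
on one of the sets $O_i$.
\end{proof}

\subsection{Thin annuli: proof of Theorems~\ref{quant}
and~\ref{main}}\label{mainproof}

\noindent{\bf Proof of Theorem~\ref{quant}.} Put $\beta=(\kappa-1)/5$.
Choose $0<\eta<\min(\gamma,\beta/(1+2\beta))$ so small that
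\begin{equation}\label{eta}
\begin{gathered}
(2+\alpha)(\chi-\eta)>2\chi+\gamma,\qquad
(\chi-\eta)(1-\eta)(1+\beta)>\chi,\\
(2\chi+\eta)(1+2\beta)<(1+\kappa)\chi.
\end{gathered}
\end{equation}
The last condition can be met because $2+4\beta<1+\kappa$. For an
integer $K\geq2$, let $\Lambda$ be the set of $y\in X$ such that
\begin{enumerate}
\item[(i)] $D_n(y)\leq Ke^{-(\chi-\eta)n}$ for all $n\geq0$;
\item[(ii)] the first property of Proposition~\ref{linear} holds with
$C(y)=K$;
\item[(iii)] some $w=(w',Q)\in L_y$ satisfies $\tr Q=1$ and
$|J^nw|\leq Ke^{(2\chi+\eta)n}$ for all $n\geq0$;
\item[(iv)] (\ref{holeeq}) holds for every linear form $\ell$ on
$L_y$.
\end{enumerate}
Almost every $y$ satisfies these conditions for all large $K$. We fix
$K$ such that $m(\Lambda)>1-\theta/2$. By the ergodic theorem and
Egorov's theorem, there is a set $G\subset\Lambda$ with
$m(G)\geq1-\theta$ on which
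\begin{equation}\label{birk}
\frac1n\#\{0\leq j<n:\ F^jy\in\Lambda\}\longrightarrow
m(\Lambda)>\frac12\quad\text{uniformly.}
\end{equation}
We define $\mu'$ as the image under $\pi$ of the restriction of $m$ to
$G$.

Let $x\in M$ and let $r$ be small. All the conditions imposed on $r$
below are independent of $x$. Put
$$n_0=\Big\lceil\frac{(1+\beta)|\log r|}{\chi}\Big\rceil,\qquad
n_1=\Big\lfloor\frac{(1+2\beta)|\log r|}{\chi}\Big\rfloor,$$
and
$$A=G\cap\pi^{-1}(S_\kappa(x,r)),\qquad
A_n=\{z\in X:\ m^n_z(A)>0\}.$$
We have to estimate $m(A)=\mu'(S_\kappa(x,r))$. The set
$A_n\in\mathcal F_n$ is the thickening of $A$ by the pieces of
generation $n$. Up to null sets, the $A_n$ decrease and contain $A$.

\begin{clai}\label{outer}
We have $m(A_{n_0})\leq\mu(B(x,3r))$.
\end{clai}

\begin{proof}
Let $y\in A$. By (\ref{birk}), there is $n\in[(1-\eta)n_0,n_0]$ with
$F^ny\in\Lambda$. By (i) and (\ref{eta}), every point of
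$\pi(\Sigma^{n_0}_y)\subset\pi(\Sigma^n_y)$ is within
$$D_n(F^ny)\leq Ke^{-(\chi-\eta)(1-\eta)n_0}\leq r$$
of $y_0$, and hence lies in $B(x,3r)$. Almost every point of $A_{n_0}$
belongs to $\Sigma^{n_0}_y$ for some $y\in A$.
\end{proof}

\begin{clai}\label{key}
For almost every $y\in A$, each $n\in[n_0,n_1)$ such that
$F^ny\in\Lambda$ is a shell time for $y$.
\end{clai}

\begin{proof}
Fix a smooth function $(p,q)\mapsto\varphi_p(q)$ on $M\times M$ which
equals $d(p,q)^2$ near the diagonal. For small $r$, the oscillation of
$\varphi_x$ on $S_\kappa(x,r)$ is at most $4r^{1+\kappa}$.

Put $y'=F^ny$, so that $y'_{-n}=y_0$. Define a linear form on
$L_{y'}$ by
$$\ell(v)=P_{y_0}\varphi_x(J^{-n}v).$$
By (\ref{taylor}), by (i) and (ii) at $y'$, and by (\ref{eta}),
\begin{equation}\label{approx}
|\varphi_x(z_{-n})-\varphi_x(y_0)-\ell(v_{y'}(z))|
\leq CK^3e^{-(2\chi+\gamma)n}\qquad\forall z\in\Sigma_{y'}.
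\end{equation}

We now bound $\|\ell\|$ from below; this is where the curvature of
spheres is used. Since $\varphi_p(\exp_pu)=|u|^2$ for small $u$, we
have $P_p\varphi_p(u,Q)=\tr Q$. Since $d(x,y_0)\leq2r$, we also have
$\|P_{y_0}\varphi_x-P_{y_0}\varphi_{y_0}\|\leq Cr$. Let $w\in L_y$ be
given by (iii) at $y$. Then $|w|\leq K$, the vector $J^nw$ belongs to
$L_{y'}$ by Proposition~\ref{linear}, and
$$\ell(J^nw)=P_{y_0}\varphi_x(w)\geq1-CKr\geq1/2.$$
Therefore $\|\ell\|\geq e^{-(2\chi+\eta)n}/(2K)$.

Let $Y$ be the set which appears in (\ref{holeeq}) for $y'$ and
$\ell$. By (iv), $m_{y'}(Y)\geq1/K$. If $z'\in Y$ and
$z\in\Sigma^K_{z'}$, then (\ref{approx}) gives
$$|\varphi_x(z_{-n})-\varphi_x(y_0)|
\geq\frac{e^{-(2\chi+\eta)n}}{2K^2}-CK^3e^{-(2\chi+\gamma)n}
\geq\frac{e^{-(2\chi+\eta)n}}{4K^2}>4r^{1+\kappa}.$$
Here $r$ is small. The second inequality uses $\eta<\gamma$ and
$n\geq n_0$, and the third uses $n\leq n_1$ and (\ref{eta}). As
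$y_0\in S_\kappa(x,r)$, it follows that
$z_{-n}\notin S_\kappa(x,r)$.

In other words, $F^{-n}\Sigma^K_{z'}$ does not meet $A$. But this set
is the support of $m^{n+K}_{F^{-n}z'}$. Hence $F^{-n}Y$ is disjoint
from $A_{n+K}$. Since $m^n_y(F^{-n}Y)=m_{y'}(Y)\geq1/K$ and
$m^n_y(A_n)=1$, we obtain (\ref{shelltime}).
\end{proof}

By (\ref{birk}) and Claim~\ref{key}, almost every point of $A$ has at
least $(n_1-n_0)/2$ shell times. Lemma~\ref{shell} and
Claim~\ref{outer} yield
$$m(A)\leq K(1-1/K)^{(n_1-n_0)/(2K)}\mu(B(x,3r)).$$
Since $n_1-n_0\geq\beta|\log r|/\chi-2$, the theorem holds with
$\delta=\beta/(4\chi K^2)$.\qed

\bigskip\noindent{\bf Proof of Theorem~\ref{main}.} The annuli
decrease when $\kappa$ increases, so it is enough to treat one value
of $\kappa>1$ at a time. For $x$ in the support of $\mu$, put
$$R(x)=\limsup_{r\to0}
\frac{\mu(S_\kappa(x,r))}{\mu(B(x,r+r^\kappa))}.$$
Let $\mu'$ be given by Theorem~\ref{quant}, and write
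$\mu-\mu'=g\mu$, where $g\geq0$ and $\int g\,d\mu\leq\theta$. For
small $r$,
$$\mu(S_\kappa(x,r))\leq r^\delta\mu(B(x,3r))
+\int_{B(x,r+r^\kappa)}g\,d\mu.$$
By (\ref{general}) and the differentiation theorem, $R\leq g$ almost
everywhere. As $\theta$ is arbitrary, $R=0$ almost everywhere. At a
point where $R=0$, the ratio $\mu(B(x,r))/\mu(B(x,r+r^\kappa))$ tends
to $1$, and (\ref{TA}) follows.\qed

\subsection{The Poisson law: proof of
Theorem~\ref{poisson}}\label{poissonproof}

Once the annuli are under control, we can use the method of moments,
much as is done for smooth measures in \cite{Do,DFL}.

Since $f$ is Lipschitz and $h_\mu(f)>0$, the Brin--Katok formula
\cite{BK} provides $s>0$ such that $\mu(B(y,\rho))\leq\rho^s$ for
almost every $y$ and all small $\rho$. We also use a theorem of
Saussol \cite{Sa1}: for a Lipschitz map with positive entropy and
superpolynomial decay of correlations of Lipschitz functions,
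$$\liminf_{\rho\to0}\frac{\log\tau_{B(y,\rho)}(y)}{|\log\rho|}
=\liminf_{\rho\to0}\frac{\log\mu(B(y,\rho))}{\log\rho}
\quad\text{almost everywhere.}$$
Thus the sets
$$W_j=\{y:\ \tau_{B(y,\rho)}(y)\geq\rho^{-s/2}\ \ \forall\rho<1/j\}$$
cover almost all of $M$. Almost every $x$ is a density point of some
$W_j$, satisfies (\ref{TA}) with $\kappa=2$, and satisfies
\begin{equation}\label{size}
r^{\dim M+1}\leq\mu(B(x,r))\leq r^s\qquad\text{for small }r.
\end{equation}
Fix such a point. Put $B=B(x,r)$, $p=\mu(B)$,
$N_1=\lceil|\log r|^2\rceil$ and $N_2=\lceil|\log r|^3\rceil$.

Choose functions $\psi$ and $\psi'$ of Lipschitz norm $O(r^{-2})$ with
$$\one_B\leq\psi\leq\one_{B(x,r+r^2)},\qquad
\one_{B(x,2r)}\leq\psi'\leq\one_{B(x,3r)},$$
and let
$$g=\psi\prod_{n=1}^{N_1}(1-\psi'\circ f^n).$$
Then $0\leq g\leq\psi$ and $\|g\|_{\Lip}\leq e^{CN_1}$. Moreover,
$g\cdot(g\circ f^n)=0$ for $1\leq n\leq N_1$. If $y\in B$ and
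$g(y)<1$, then $\tau_{B(y,4r)}(y)\leq N_1$, so that $y\notin W_j$ when
$r$ is small. Together with (\ref{TA}), this gives
\begin{equation}\label{L1}
\|\psi-\one_B\|_{L^1(\mu)}=o(p),\qquad
\|g-\one_B\|_{L^1(\mu)}=o(p).
\end{equation}

Let $\mathcal I=\{n\geq1:np\in I\}$, so that
$p\,\#\mathcal I\to|I|$. We claim that for every $k\geq1$,
\begin{equation}\label{moments}
\sum_{\substack{i_1<\dots<i_k\\ i_1,\dots,i_k\in\mathcal I}}
\int\prod_{l=1}^kg\circ f^{i_l}\,d\mu\longrightarrow\frac{|I|^k}{k!}.
\end{equation}
For $k=1$ this follows from (\ref{L1}). For $k\geq2$, we distinguish
three cases according to the smallest gap
$\Delta=\min_l(i_{l+1}-i_l)$.
\begin{itemize}
\item If $\Delta\leq N_1$, the integral vanishes.
\item If $N_1<\Delta\leq N_2$, we bound $g$ by $\psi$. By mixing and
(\ref{size}), the integral is at most
$(\int\psi\,d\mu)^k+O(r^{-2k}e^{-c_kN_1})=O(p^k)$. There are
$O(N_2p^{1-k})$ tuples with $\Delta\leq N_2$, so these terms
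contribute $O(N_2p)=o(1)$.
\item If $\Delta>N_2$, the integral equals
$(\int g\,d\mu)^k+O(e^{kCN_1-c_kN_2})=(1+o(1))p^k$. The number of such
tuples is $(|I|^k/k!+o(1))p^{-k}$.
\end{itemize}
This proves (\ref{moments}).

Let $y$ have law $\mu$. Conditionally on $y$, let $\zeta_n$,
$n\in\mathcal I$, be independent Bernoulli variables with means
$g(f^n(y))$. The sum in (\ref{moments}) is the $k$-th binomial moment
of $\sum\zeta_n$. Hence $\sum\zeta_n$ converges in law to a Poisson
variable of mean $|I|$. By (\ref{L1}), the probability that
$\zeta_n\neq\one_B(f^n(y))$ for some $n\in\mathcal I$ is at most
$\#\mathcal I\cdot o(p)=o(1)$. This proves the first assertion.

Taking $I=(0,t]$, we get $\mu\{p\tau_B>t\}\to e^{-t}$. By a theorem of
Haydn, Lacroix and Vaienti \cite{HLV}, for sets of measure tending to
$0$ in an ergodic system, the rescaled hitting times converge to the
exponential law of mean $1$ if and only if the rescaled return times
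do. This gives the second assertion.\qed

\end{document}
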